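\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.2cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
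\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Compact hypercomplex manifolds of dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C26, 53C29, 53C12.}
\keywords{Hypercomplex manifold, Obata connection, holonomy, Swann bundle, special linear group.}

\begin{document}

\begin{abstract}
We determine the structure of compact simply connected hypercomplex manifolds of real dimension 8. Such a manifold is hyper-K\"ahler, or it is fibred in tori or Hopf surfaces over a hyper-K\"ahler orbifold, or it is an arbitrarily small deformation of a twisted Swann bundle over an anti-self-dual orbifold. The same holds if the fundamental group has property (T). Moreover, every compact hypercomplex 8-manifold with Obata holonomy $\GL(2,\H)$ is of the last kind. No special metric and no symmetry is assumed. As applications, we exhibit infinitely many simply connected parallelizable closed 8-manifolds without hypercomplex structures, and we show that the quotient of $\SL(3,\R)$ by a uniform lattice carries no hypercomplex structure, invariant or not.
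\end{abstract}

\maketitle

\section{Introduction}

A hypercomplex structure on a manifold $M$ consists of three complex structures with $J_1J_2=-J_2J_1=J_3$. It makes each tangent space an $\H$-module, so that $\dim M=4n$. By a theorem of Obata \cite{Ob}, it is preserved by exactly one torsion-free connection $\nabla$, whose holonomy therefore lies in $\GL(n,\H)$.

For $n=1$ the compact examples were listed by Boyer \cite{Boyer}: flat tori, K3 surfaces and quaternionic Hopf surfaces. For $n=2$ no such description has been available, even for simply connected manifolds. Three sources of simply connected examples are known. The first is hyper-K\"ahler geometry. The second is the twist construction of Joyce \cite{Joyce} and Swann \cite{Swann}, which produces bundles of tori or of Hopf surfaces over a K3 surface. The third, also due to Joyce and studied by Pedersen, Poon and Swann \cite{PPS}, starts from an anti-self-dual 4-manifold with a circle instanton. It yields a bundle with fibre locally $S^1\times \SU(2)$, called a \emph{twisted Swann bundle}. These bundles carry an \emph{Euler field}, that is, a vector field $X$ with $\nabla X=\Id$. The group $\SU(3)$ is one of them, and Soldatenkov \cite{Sol} used its Euler field to prove that its holonomy is $\GL(2,\H)$. For other compact groups see \cite{BFGVe}.

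Earlier structure results in dimension 8 need additional hypotheses. Grantcharov, Lejmi and Verbitsky \cite{GLV} decided which compact manifolds with holonomy in $\SL(2,\H)$ admit an HKT metric. The work closest to ours is that of Brienza, Fino, Grantcharov and Verbitsky \cite{BFGV}. They introduced the \emph{Ricci foliation}, the kernel of the Ricci form of $\nabla$, and proved that a compact simply connected non-hyper-K\"ahler 8-manifold with a \emph{strong HKT metric} is a Hopf fibration over a 4-orbifold. There the Euler field is supplied by the metric, as the vector field of a generalized Ricci soliton. In the homogeneous setting, Andrada, Garrone and Tolcachier \cite{AGT} showed that $\SL(3,\R)$ has no \emph{left-invariant} hypercomplex structure. They also found a non-invariant one, and pointed out that it need not descend to the compact quotients.

In this article we show that the three constructions account for the whole simply connected picture. Our main result, Theorem \ref{thm:main}, states that a compact simply connected hypercomplex 8-manifold
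\begin{itemize}
\item is hyper-K\"ahler, or
\item has a Seifert fibration over a hyper-K\"ahler 4-orbifold whose general fibre is a torus or a Hopf surface, or
\item has an Euler field, and becomes a twisted Swann bundle over a compact anti-self-dual orbifold after an arbitrarily small deformation.
\end{itemize}
In fact it suffices that the fundamental group have Kazhdan's property (T).

The core of the argument needs no assumption on the fundamental group. We prove that a compact hypercomplex 8-manifold with non-zero Ricci form has either a parallel quaternionic line subbundle or an Euler field (Theorem \ref{thm:ricci}). Thus a symmetry group locally isomorphic to $\H^*$ is forced by integrability and compactness alone. In particular, up to small deformation, every compact 8-manifold with holonomy $\GL(2,\H)$ is a twisted Swann bundle (Corollary \ref{cor:full}). The proof combines Chern--Weil theory along the leaves of the Ricci foliation with a Riccati equation, of the kind used for nullity foliations \cite{Ferus} and Monge--Amp\`ere foliations \cite{BK}. Holonomy in $\SL(2,\H)$ is treated in Section \ref{sec:SL} by adapting the harmonic map methods of Corlette \cite{Cor} and Sampson \cite{Sam}.

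We give two applications in Section \ref{sec:non}. First, if a compact simply connected hypercomplex 8-manifold is not hyper-K\"ahler, then $b_2$ determines its Betti numbers up to two possibilities (Corollary \ref{cor:betti}). This rules out infinitely many parallelizable manifolds. To our knowledge, these are the first closed almost hypercomplex manifolds of dimension greater than four shown to have no hypercomplex structure. Second, no quotient of $\SL(3,\R)$ by a uniform lattice admits a hypercomplex structure (Theorem \ref{thm:SL3}), which strengthens the non-existence theorem of \cite{AGT}.

We do not treat manifolds that have zero Ricci form but no parallel volume form. These have $b_1>0$, and include the Hopf manifolds.

\section{Preliminaries}\label{sec:prelim}

All manifolds are connected, and $K$ denotes a constant that may change from line to line.

\subsection{Hypercomplex structures}

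The quaternions act on $TM$ on the left, with $i,j,k$ acting as $J_1,J_2,J_3$. A \emph{quaternionic line} is an $\H$-module of real dimension 4. It has a canonical orientation and conformal structure. A 2-form $\beta$ is \emph{anti-self-dual} if $\beta(qY,qZ)=\beta(Y,Z)$ for all unit quaternions $q$. On a quaternionic line this is the usual notion, so that $\beta\wedge\beta=-|\beta|^2\vol$.

The curvature $R$ of the Obata connection $\nabla$ is an anti-self-dual 2-form with values in the $\H$-linear endomorphisms (see \cite{Sol}). The \emph{Ricci form} is $\rho=\tr R$. For a volume form $\mu$, define $\theta_\mu$ by $\nabla\mu=-\theta_\mu\otimes\mu$. Then
\begin{equation}\label{eq:theta}
\rho=d\theta_\mu,\qquad \Lie_Y\mu=(\tr\nabla Y-\theta_\mu(Y))\,\mu .
\end{equation}
In particular, if $\rho\equiv0$ and $b_1(M)=0$, there is a parallel volume form and the holonomy lies in $\SL(n,\H)$.

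By the twistor construction, $M$ has a real analytic structure for which the $J_a$ and $\nabla$ are analytic (see \cite{Ver}). For an analytic connection, a parallel section or subbundle defined on a small open set extends to the universal cover \cite[II.10]{KN}.

\begin{lemma}\label{lem:sym}
A symmetric $\R$-bilinear map $b$ between $\H$-modules which is $\H$-linear in the second variable vanishes.
\end{lemma}

\begin{proof}
We have $ij\,b(Y,Z)=b(iY,jZ)=ji\,b(Y,Z)$.
\end{proof}

\subsection{Euler fields and twisted Swann bundles}\label{sub:euler}

Hypercomplex manifolds with an Euler field are called conical in \cite{CH}. Since $\Lie_YJ_a=[J_a,\nabla Y]$ for every vector field $Y$, we have
\begin{equation}\label{eq:euler}
\nabla X=\Id\quad\Longleftrightarrow\quad \Lie_XJ_a=0 \text{ for all } a, \text{ and } \Lie_{J_1X}J_2=-2J_3.
\end{equation}
If $X$ is an Euler field or a parallel field, then $R(\cdot,\cdot)X=0$. By the Bianchi identity $R(X,Y)Z$ is then symmetric in $Y,Z$, so Lemma \ref{lem:sym} gives
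\begin{equation}\label{eq:nullity}
R(X,\cdot)=0,\qquad \iota_X\rho=0 .
\end{equation}
For an Euler field and $p,q\in\H$ we have $[pX,qX]=(qp-pq)X$. On a compact manifold these fields generate an action of $\R\times\SU(2)$. It preserves the sphere of complex structures, and hence $\nabla$.

Let $B$ be a compact oriented Riemannian 4-orbifold which is anti-self-dual, that is, $W^+=0$. Take a principal circle orbibundle over $B$ with a connection whose curvature is anti-self-dual. Its fibre product with the frame bundle of $\Lambda^+B$ is a principal $S^1\times\SO(3)$-orbibundle with a connection. Each of its points defines a triple of complex structures on the horizontal space, and the vertical space $\R\oplus\mathfrak{su}(2)$ is identified with $\H$. The resulting structure is hypercomplex \cite{Joyce,PPS}. A manifold which is a finite orbifold covering of such a space is a \emph{twisted Swann bundle} over $B$. The next lemma is essentially contained in \cite{PPS}.

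\begin{lemma}\label{lem:swann}
A compact hypercomplex 8-manifold with a nowhere vanishing Euler field $X$ whose flow is periodic is a twisted Swann bundle.
\end{lemma}

\begin{proof}
The group $G=S^1\times\SU(2)$ acts locally freely, and the orbits are tangent to $\V=\H X$. The conformal structure of $TM/\V$ descends to the orbifold $B=M/G$. Let $x\in M$ and let $L=\sum t_aJ_a$ with $\sum t_a^2=1$. An $L$-complex surface through $x$ transverse to $\V$ projects to an integrable orthogonal complex structure on a chart of $B$. As $L$ varies, we obtain every positive orthogonal complex structure on the tangent space at the image of $x$. Hence $W^+=0$ \cite{AHS}.

Choose a $G$-invariant volume form $\mu$, and put $\theta=\frac18\theta_\mu$. By \eqref{eq:theta}, $\theta(X)=1$ and $\theta(J_aX)=0$. So $\theta$ is a connection on $M/\SU(2)\to B$, with anti-self-dual curvature $\frac18\rho$. The largest $\H$-invariant subbundle $\mathcal H$ of $\ker\theta$ is a $G$-invariant complement of $\V$. The $\mathcal H$-component of $\nabla_YZ$, for horizontal lifts $Y,Z$, defines a torsion-free conformal connection on $B$. It preserves the volume form $\mu(X,J_1X,J_2X,J_3X,\cdot)$, because $\nabla_Y\mu=0$ and $\nabla_Y(qX)\in\mathcal H$. It is therefore the Levi-Civita connection of a metric in the conformal class. The $J_a$ are parallel for it along curves tangent to $\mathcal H$. Thus $\mathcal H$ is the horizontal distribution of the construction above.
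\end{proof}

\subsection{Foliations and property (T)}\label{sub:fol}

An object on a foliated manifold is \emph{projectable} if it descends to the local leaf spaces. We use the following results on foliations of compact manifolds.

\begin{enumerate}
\item[(F1)] An analytic transversely conformal foliation of codimension at least 3 is Riemannian, or it is transversely modelled on the conformal sphere \cite{Tar}.
\item[(F2)] If $b_1(M)=0$, a Riemannian foliation is taut \cite{Alv,Dom}. If it is also oriented and transversely oriented, of codimension $r$, there is then a form $\chi$, positive on the leaves, such that $\int_M\chi\wedge d\beta=0$ for all projectable $(r-1)$-forms $\beta$.
\item[(F3)] A Riemannian foliation has a locally constant sheaf $\fa$ of Lie algebras of transverse Killing fields. These fields preserve all globally defined projectable tensors, and their orbits give the closures of the leaves. If $\fa=0$, the leaves are the fibres of a Seifert fibration over a Riemannian orbifold \cite{Mol}.
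\end{enumerate}

Finite groups have property (T), and so do lattices in $\SL(3,\R)$ and in its double cover. A discrete group with property (T) has finite abelianization, and it is finite if it is amenable. It fixes a point in each isometric action on a Euclidean or real hyperbolic space. See \cite{BHV} for these facts.

\section{Hypercomplex 8-manifolds with non-zero Ricci form}\label{sec:ricci}

Throughout this section $M$ is a compact hypercomplex 8-manifold with $\rho\not\equiv0$. By analyticity, the open set $U=\{\rho\neq0\}$ is dense. Norms refer to a fixed hyper-Hermitian metric $g$.

\begin{theorem}\label{thm:ricci}
The kernel of $\rho|_U$ extends to a quaternionic line subbundle $\V\subset TM$, tangent to a foliation with flat totally geodesic leaves. Moreover, either $\V$ is parallel, or $\V=\H X$ for a nowhere vanishing Euler field $X$.
\end{theorem}

\subsection{The Ricci foliation}

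By the spectral theorem, each tangent space is an orthogonal sum of two quaternionic lines, with respect to which $\rho=\rho_1+\rho_2$. Hence $\rho^4=6\rho_1^2\wedge\rho_2^2\geq0$. Since $\rho$ is exact, $\rho^4\equiv0$. Therefore $\V=\ker\rho$ is a quaternionic line bundle over $U$, and it is integrable because $d\rho=0$. This is the Ricci foliation of \cite{BFGV}. Its leaves are totally geodesic, by Lemma \ref{lem:sym} applied to the second fundamental form.

Put $\N=TU/\V$, and write $\equiv$ for equality modulo $\V$. The letters $V,W$ denote sections of $\V$. Define $C_V\in\End_\R(\N)$ by
\[ C_VZ\equiv\nabla_ZV .\]
Then $C_{qV}=qC_V$, and $\V$ is parallel if and only if $C=0$. Along the leaves $\nabla$ induces a connection on $\N$, and
\begin{equation}\label{eq:bott}
\nabla_VZ\equiv C_VZ\qquad\text{for projectable } Z.
\end{equation}
The form $\rho$ is projectable. On $\N$ it is a multiple of a K\"ahler form of length comparable to $|\rho|$. So the identity $\rho(C_VZ,\cdot)=-(\nabla_Z\rho)(V,\cdot)$ gives
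\begin{equation}\label{eq:weak}
|C|\leq K/|\rho| .
\end{equation}

The closed form $\rho^2$ is a transverse invariant measure, and it allows us to integrate by parts along the leaves. Let $d_\V$ be the leafwise differential.

\begin{lemma}\label{lem:stokes}
Let $w\geq0$ be a continuous function on $M$ which is smooth on $U_0=\{w>0\}$, with $U_0\subset U$. Let $\Upsilon$ be a smooth leafwise 3-form on $U_0$ such that $d_\V\Upsilon\geq0$. If $|\rho|^2\,|\Upsilon|\,|d_\V\log w|$ is bounded, then $d_\V\Upsilon=0$.
\end{lemma}

\begin{proof}
The product of a form with $\rho^2$ depends only on the restriction of that form to $\V$. Let $\chi\geq0$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and put $\chi_\varepsilon=\chi(w/\varepsilon)$. By Stokes' theorem,
\[ \Big|\int_M\chi_\varepsilon\, d_\V\Upsilon\wedge\rho^2\Big|=\Big|\int_M d_\V\chi_\varepsilon\wedge\Upsilon\wedge\rho^2\Big|\leq K\vol\{0<w\leq2\varepsilon\}. \]
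The right side tends to $0$ with $\varepsilon$, and the integrand on the left has constant sign.
\end{proof}

\begin{proposition}\label{prop:flat}
The bundles $\V$ and $\N$ are flat along the leaves, and
\begin{equation}\label{eq:riccati}
(\nabla_VC)_W=-C_WC_V .
\end{equation}
\end{proposition}

\begin{proof}
The $\H$-linear endomorphisms of a quaternionic line are spanned by the identity and three anticommuting complex structures. So each of the leafwise curvatures $F=F^\V,F^\N$ has four components $F_0,\dots,F_3$. They are anti-self-dual, and
\[ \tr F=4F_0,\qquad \tr(F\wedge F)=4\big(-|F_0|^2+|F_1|^2+|F_2|^2+|F_3|^2\big)\vol_\V .\]
Both curvatures are bounded, since they are blocks of $R$.

By \eqref{eq:bott}, the connection on $\N$ is the flat Bott connection plus $C$. Hence $\tr F^\N=d_\V\lambda$ with $\lambda=\tr C$. The form $\Upsilon=-\lambda\wedge d_\V\lambda$ satisfies $d_\V\Upsilon=|d_\V\lambda|^2\vol_\V$, and $|\Upsilon|\leq K/|\rho|$ by \eqref{eq:weak}. Lemma \ref{lem:stokes} with $w=|\rho|$ gives $F_0^\N=0$. Since $\tr F^\V+\tr F^\N=\rho|_\V=0$, also $F_0^\V=0$.

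Consequently the restriction of $\tr(R\wedge R)$ to the leaves is non-negative. This form is closed and $\rho^2$ is exact, so $\int_M\tr(R\wedge R)\wedge\rho^2=0$. It follows that $F^\V=F^\N=0$.

The Bianchi identity now shows that $R(V,Z)W$ modulo $\V$ is symmetric in $V,W$. It vanishes by Lemma \ref{lem:sym}. On the other hand, for projectable $Z$,
\[ R(V,Z)W\equiv\nabla_V(C_WZ)-C_{\nabla_VW}Z\equiv(\nabla_VC)_WZ+C_WC_VZ .\qedhere\]
\end{proof}

By \eqref{eq:bott} and \eqref{eq:riccati}, a projectable section $Z$ of $\N$ has vanishing second covariant derivative along the leaves. In a parallel frame along a leafwise geodesic with initial vector $V$, we thus have
\begin{equation}\label{eq:affine}
Z(t)=(1+tC_V)Z(0).
\end{equation}

\begin{lemma}\label{lem:bounded}
The tensor $C$ is bounded on $U$.
\end{lemma}

\begin{proof}
Choose $\varepsilon>0$ such that all geodesics with initial vector of length at most $\varepsilon$ are defined on $[0,1]$. Let $p\in U$ and $V\in\V_p$ with $|V|\leq\varepsilon$. Given $Y,Z\in T_pM$, choose $Y'\equiv C_VY$ and $Z'\equiv C_VZ$, and transport the four vectors parallelly along $\exp(tV)$. While the geodesic stays in $U$, it lies in a leaf, and \eqref{eq:affine} gives
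\[ \rho(Y+tY',Z+tZ')=\rho_p(Y,Z).\]
The left side is continuous on $[0,1]$ and $\rho_p\neq0$, so the geodesic cannot leave $U$. Taking $t=1$, we see that $1+C_V$ is injective on $\N_p$.

Now let $W\in\V_p$ and $Z\in\N_p$ with $C_WZ\neq0$. There is $x\in\H$ with $C_{xW}Z=-Z$, and $|x|=|Z|/|C_WZ|$. Hence $|xW|>\varepsilon$, that is, $|C_WZ|<|W||Z|/\varepsilon$.
\end{proof}

\subsection{Construction of the Euler field}

We show first that each $C_V$ is multiplication by a quaternion.

\begin{proposition}\label{prop:scalar}
There is an $\H$-linear map $\xi\colon\V\to\H$ such that $C_VZ=\xi(V)Z$.
\end{proposition}

\begin{proof}
Fix $p\in U$ and $0\neq V_0\in\V_p$, and use the affine coordinate $x\mapsto\exp(xV_0)$, $x\in\H$, on the leaf. Identify $\N$ with $\H$ by a parallel $\H$-linear trivialization. Let $r_1,r_2,r_3=r_1r_2$ be anticommuting $\H$-linear complex structures on $\H$. A real endomorphism of $\H$ can be written uniquely as $a_0+\sum a_mr_m$, where the $a_m\in\H$ act on the left. Its transpose is $\bar a_0-\sum\bar a_mr_m$, and the anti-self-dual forms correspond to the real span of the $r_m$.

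We may assume that $\rho_p$ is a multiple of $r_1$. Write $c=C_{V_0}=a_0+\sum a_mr_m$ at $p$. By \eqref{eq:affine}, $\rho_x((1+xc)\,\cdot\,,(1+xc)\,\cdot\,)=\rho_p$. Inverting matrices, we find that
\[ (1+xc)\,r_1\,(1+xc)^t\in\operatorname{span}_\R\{r_1,r_2,r_3\}\qquad\text{for all small } x. \]
We look at the component that contains no $r_m$. Since $cr_1=-a_1+a_0r_1+a_3r_2-a_2r_3$, this component is
\[ -2\operatorname{Im}(xa_1)+x(a_3\bar a_2-a_2\bar a_3)\bar x .\]
Therefore $a_1=0$, and $a_2,a_3$ are linearly dependent over $\R$. It follows that $c\in\H\oplus\H r$ for some complex structure $r$ in the span of $r_2,r_3$.

This space is an algebra. So at the point $x$ of the leaf, for $V\in\H$,
\[ C_V=Vc(1+xc)^{-1}=V(a+br), \]
where $a,b$ are $\H$-valued functions of $x$. Equation \eqref{eq:riccati} becomes
\[ \partial_Va=-aVa+bVb,\qquad \partial_Vb=-aVb-bVa .\]
Hence $\partial_V|b|^2=-4|b|^2\Re(Va)$. Using $\sum_{V\in\{1,i,j,k\}}VaV=-2\bar a$, we obtain for the flat Laplacian of the leaf
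\begin{equation}\label{eq:bochner}
\Delta|b|^2=16|b|^2|a|^2-4|b|^2\big(2|a|^2-2|b|^2\big)=8|b|^2\big(|a|^2+|b|^2\big).
\end{equation}

To use this globally, write $C_V=\xi(V)+C'_V$, with $\xi(V)\in\H$ and $C'_V$ orthogonal to $\H$ in $\End_\R(\N)$. Locally $\xi(V)=Va$ and $|b|=|C'_V|/|V|$. The product of $|b|^2$ with the Hodge star on leafwise 1-forms is conformally invariant. So
\[ \Upsilon=*\,d_\V|b|^2=-4|b|^2*\Re\xi \]
is a well-defined smooth leafwise 3-form on $U$. It is bounded by Lemma \ref{lem:bounded}, and $d_\V\Upsilon\geq0$ by \eqref{eq:bochner}. Lemma \ref{lem:stokes} with $w=|\rho|$ gives $b=0$.
\end{proof}

Equation \eqref{eq:riccati} now reads
\begin{equation}\label{eq:xi}
(\nabla_V\xi)(W)=-\xi(W)\xi(V).
\end{equation}
On the open set $U_0=\{\xi\neq0\}\subset U$, let $X$ be the section of $\V$ with $\xi(X)=1$.

\begin{proposition}\label{prop:local}
We have $\nabla X=\Id$ on $U_0$.
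\end{proposition}

\begin{proof}
Differentiating $\xi(X)=1$ and using \eqref{eq:xi} gives $\nabla_VX=V$. Also $\nabla_ZX\equiv C_XZ=Z$. Hence
\[ \nabla_ZX=Z+m(Z)X \]
for an $\H$-valued 1-form $m$ which vanishes on $\V$. Differentiating again,
\begin{equation}\label{eq:RX}
R(Y,Z)X=m(Z)Y-m(Y)Z+\big(dm(Y,Z)+[m(Z),m(Y)]\big)X .
\end{equation}
We use twice that the left side is anti-self-dual.

First work modulo $\V$. For a unit quaternion $q$, put $m_q(Z)=m(qZ)q-m(Z)$. Then $m_q(Z)Y=m_q(Y)Z$ in $\N$. Identify $\N$ with $\H$. Taking $Y=1$ gives $m_q(Z)=eZ$ for some $e\in\H$, and then $eZY=eYZ$ forces $e=0$. Therefore
\begin{equation}\label{eq:anti}
m(qZ)=m(Z)\bar q\qquad\text{for all } q\in\H .
\end{equation}

Next take $Y=V\in\V$. Then $R(V,Z)X=S(V,Z)X$, where $S(V,Z)=dm(V,Z)+m(Z)\xi(V)$. Since $(\nabla_Zm)(V)=-m(\xi(V)Z)$, equation \eqref{eq:anti} gives
\[ S(V,Z)=(\nabla_Vm)(Z)+2\Re\xi(V)\,m(Z). \]
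Thus $S(V,qZ)=S(V,Z)\bar q$. Together with anti-self-duality, this yields $S(qV,Z)=S(V,Z)q$. Computing $S(ijV,Z)$ in two ways, we get $S(V,Z)ij=S(V,Z)ji$, so $S=0$. For projectable $Z$ this says that
\begin{equation}\label{eq:weight}
V(m(Z))=-m(Z)\xi(V).
\end{equation}

By \eqref{eq:bott} and Proposition \ref{prop:scalar}, the conformal structure of $\N$ is projectable. So is the metric $\gamma$ in this class for which $\rho$ has unit length. By \eqref{eq:anti}, the function $f=|m(Z)|^2/\gamma(Z,Z)$ does not depend on $Z\neq0$. Write $\xi=\xi_0+i\xi_1+j\xi_2+k\xi_3$. By \eqref{eq:weight}, $d_\V f=-2f\xi_0$. By \eqref{eq:xi}, $d_\V\xi=\xi\wedge\xi$, so $\xi_1\wedge\xi_2\wedge\xi_3$ is leafwise closed. Hence
\[ \Upsilon=\frac{\xi_1\wedge\xi_2\wedge\xi_3}{1+f}\qquad\text{satisfies}\qquad d_\V\Upsilon=\frac{2f}{(1+f)^2}\,\xi_0\wedge\xi_1\wedge\xi_2\wedge\xi_3\geq0 .\]
By Lemma \ref{lem:bounded} and \eqref{eq:xi}, both $\Upsilon$ and $d_\V\log|\xi|$ are bounded, and $w=|\xi||\rho|$ extends continuously by zero to $M$. Lemma \ref{lem:stokes} gives $f=0$, that is, $m=0$.
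\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ricci}]
Suppose that $\xi\equiv0$, so that $\V$ is parallel on $U$. Its restriction to a small open set extends to a parallel subbundle on the universal cover $\widetilde M$. By analyticity, this subbundle lies in $\ker\rho$. It therefore equals $\ker\rho$ on a dense set, and it descends to $M$. The leaves are flat by Proposition \ref{prop:flat} and continuity.

Otherwise, Proposition \ref{prop:local} gives an Euler field on a non-empty open set. Euler fields correspond to the parallel sections $(X,1)$ of $TM\oplus\R$ for the analytic connection $(Y,f)\mapsto(\nabla Y-f\Id,df)$. So $\widetilde M$ has an Euler field. The difference $P$ of two such fields is parallel, and it lies in $\ker\rho$ by \eqref{eq:nullity}. Then $\xi(P)=C_P=0$, and so $P=0$. Being unique, the Euler field descends to a field $X$ on $M$.

The flow $\varphi_t$ of $X$ preserves $\rho$, by \eqref{eq:nullity}. A zero of $X$ would be a source, and near it we would have $\rho=\lim_{t\to-\infty}\varphi_t^*\rho=0$. Hence $X$ vanishes nowhere, and $\H X$ extends $\ker\rho|_U$.
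\end{proof}

\subsection{Deformation to a twisted Swann bundle}

\begin{theorem}\label{thm:swann}
Suppose that $M$ has the Euler field $X$ of Theorem \ref{thm:ricci}. Then the closure of its flow is a torus, and there are arbitrarily small deformations of the hypercomplex structure which make $M$ a twisted Swann bundle over a compact anti-self-dual orbifold.
\end{theorem}

\begin{proof}
The foliation $\V=\H X$ is analytic and transversely conformal. Let $\gamma$ be a projectable metric in the conformal class, defined on some open set. Let $\mu$ be the volume form with $\mu(X,J_1X,J_2X,J_3X,\cdot)=\vol_\gamma$. It is $X$-invariant, so $\theta_\mu(X)=8$, and
\[ g_\gamma=\gamma+\sum_{q\in\{1,i,j,k\}}(\theta_\mu\circ q)^2 \]
is a Riemannian metric. Its value at a point depends continuously on the 1-jet of $\gamma$, and $\varphi_t^*g_\gamma=g_{\varphi_t^*\gamma}$.

We claim that $d\varphi_t$ is bounded uniformly in $t$. We use (F1). If the foliation is Riemannian, its transverse volume form determines a global $\gamma$, and $\varphi_t$ preserves $g_\gamma$.

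Otherwise, choose finitely many foliation charts $p_j\colon O_j\to D_j$, with connected fibres, which map conformally onto round balls $D_j\subset S^4$. Choose also compact sets $O_j'\subset O_j$ that cover $M$. We have $\rho=p_j^*\rho_j$, where $\rho_j$ is analytic and not identically zero. If $x\in O'_j$ and $\varphi_t(x)\in O'_k$, then $p_k\circ\varphi_t=\psi\circ p_j$ near $x$, for a M\"obius transformation $\psi$. The intersection of two round balls is connected, so $\psi^*\rho_k=\rho_j$ on all of $D_j\cap\psi^{-1}(D_k)$.

Suppose that these transformations do not lie in a compact set. Then, for some $j,k$, there are a sequence $\psi_n$ of them and points $z_\pm\in S^4$ such that $\psi_n^{\pm1}$ converges to the constant $z_\pm$ in $C^1_{\rm loc}(S^4\setminus\{z_\mp\})$. Each $\psi_n$ sends a point of $p_j(O_j')$ into $p_k(O'_k)$, so $z_+\in D_k$ or $z_-\in D_j$. In the first case $\rho_j=\lim\psi_n^*\rho_k=0$ on $D_j\setminus\{z_-\}$. In the second case $\rho_k=0$ in the same way. Both are impossible. Hence the $\psi$ lie in a compact set. Applying the first paragraph to the round metric in each chart proves the claim.

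The affine transformations of $(M,\nabla)$ form a Lie group which acts properly on the frame bundle. So the closure of the flow is a torus $T$. It preserves the $J_a$ and $X$, and therefore it commutes with the action of $\SU(2)$.

The deformation is a twist in the sense of \cite{Joyce,Swann}. Choose a volume form $\mu$ invariant under $T\times\SU(2)$ and put $\theta=\frac18\theta_\mu$, so that $\theta(X)=1$ and $\theta(J_aX)=0$. Choose a small $Y\neq0$ in the Lie algebra of $T$ such that $X'=X+Y$ generates a circle. Define
\[ A=\Id+\theta\otimes Y,\qquad J_a'=AJ_aA^{-1}. \]
On the dense set where $Y\neq0$, there are local frames of $Y$-invariant fields of type $(0,1)$ for $J_a$. For two such fields,
\[ [AZ,AZ']=A[Z,Z']+d\theta(Z,Z')\,Y=A[Z,Z'], \]
since $d\theta$ is anti-self-dual. So each $J'_a$ is integrable. We have $X'=AX$ and $J_1'X'=J_1X$, and both fields preserve $A$. By \eqref{eq:euler}, $X'$ is an Euler field for the new structure. Lemma \ref{lem:swann} now applies.
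\end{proof}

Holonomy $\GL(2,\H)$ implies that $\rho\not\equiv0$, and it excludes parallel subbundles. Theorems \ref{thm:ricci} and \ref{thm:swann} therefore give the following.

\begin{corollary}\label{cor:full}
Every compact hypercomplex 8-manifold with Obata holonomy $\GL(2,\H)$ has an Euler field, and an arbitrarily small deformation of it is a twisted Swann bundle.
\end{corollary}

\section{Hypercomplex 8-manifolds with a parallel volume form}\label{sec:SL}

\begin{theorem}\label{thm:SL}
A compact hypercomplex 8-manifold with holonomy contained in $\SL(2,\H)$ is hyper-K\"ahler or has a parallel quaternionic line subbundle.
\end{theorem}

Let $\mu$ be a parallel volume form. Let $\Sy$ be the rank 6 bundle of quadratic forms on $TM$ that are invariant under the unit quaternions. In an $\H$-basis of unit volume, these are Hermitian matrices $\left[\begin{smallmatrix}s_1&s_3\\ \bar s_3&s_2\end{smallmatrix}\right]$. The formula $\la s,s\ra=s_1s_2-|s_3|^2$ defines a parallel metric of signature $(1,5)$ on $\Sy$. The positive definite forms fill the future cone, and the kernel of a non-zero null form is a quaternionic line. So we must find a parallel timelike section or a parallel null line in $\Sy$.

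Fix a hyper-Hermitian metric $g$ and put $\Delta=\tr_g\nabla^2$. For a section $s$ of $\Sy$, define a section $\Box s$ of $\Sy\otimes\Sy$ by
\[ \Box s\,(Y,Y)=\sum_{q\in\{1,i,j,k\}}\nabla^2_{qY,qY}\,s .\]
The operator $\tr_g$ on $\Sy$ is a positive multiple of $\la g,\cdot\ra$, and $\tr_g\Box s=4\Delta s$.

\begin{lemma}\label{lem:int}
For every section $s$ of $\Sy$ we have $\int_M\la\Box s,\Box s\ra\,\mu=0$ and $\int_M\tr(\Box s)\,\mu=0$. Here $\tr$ is the contraction of the two factors by $\la\cdot,\cdot\ra$.
\end{lemma}

\begin{proof}
The second integrand is a contraction of $\nabla^2s$ with a parallel tensor, hence a divergence.

For the first, take types with respect to $J_1$. The formula $\Omega_\sigma(Y,Z)=\sigma(Y,J_2Z)$, for $Y,Z\in T^{1,0}$, identifies $\Sy\otimes\C$ with $\Lambda^{2,0}$. We have $\Omega_\sigma\wedge\Omega_{\sigma'}=\la\sigma,\sigma'\ra\Theta$ for a parallel $(4,0)$-form $\Theta$. Let $\beta$ be the $(1,0)$-form with values in $\Sy\otimes\C$ given by $\beta(Z)=\nabla_{J_2Z}s$. Then
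\[ \partial\beta(Y,Z)=\nabla^2_{Y,J_2Z}s-\nabla^2_{Z,J_2Y}s .\]
The skew part of $\nabla^2s$ does not contribute, because $R(Y,J_2Z)=R(Z,J_2Y)$. The symmetric part gives $2\partial\beta=\Omega_{\Box s}$. Moreover $\partial\partial\beta=0$, since $R$ has type $(1,1)$. Therefore
\[ \la\Box s,\Box s\ra\,\Theta\wedge\bar\Theta=4\,d\big(\la\beta\wedge\partial\beta\ra\wedge\bar\Theta\big).\qedhere\]
\end{proof}

A \emph{unit section} is a future-pointing section $h$ of $\Sy$ with $\la h,h\ra=1$, that is, a section of a bundle of hyperbolic 5-spaces. Its energy density is $e=-\tr_g\la\nabla h,\nabla h\ra\geq0$, and its tension is $\tau(h)=\Delta h-eh\in h^\perp$. The following result is a variant of Corlette's theorem \cite{Cor}. Since $\nabla$ is not flat and $\Delta$ need not be symmetric, we prove it by the continuity method of Uhlenbeck and Yau \cite{UY}.

\begin{proposition}\label{prop:harm}
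If $\Sy$ has no parallel null line, there is a unit section with $\tau(h)=0$.
\end{proposition}

\begin{proof}
Take any unit section $h_1$, put $\tau_1=\tau(h_1)$, and let $h_0=(1-\la\tau_1,\tau_1\ra)^{1/2}h_1-\tau_1$. For $0<\varepsilon\leq1$ consider the equation
\begin{equation}\label{eq:cont}
\tau(h)=\varepsilon(uh-h_0),\qquad u=\la h,h_0\ra\geq1 .
\end{equation}
It is solved by $h_1$ when $\varepsilon=1$. Its linearization, on sections $\eta$ of $h^\perp$, is $\Delta^\perp\eta-\mathcal R\eta-\varepsilon u\eta$. Here $\Delta^\perp$ uses the induced connection, and $\mathcal R\geq0$ because hyperbolic space has negative curvature. This operator has index zero, and it is injective by the maximum principle. So the set of $\varepsilon$ for which \eqref{eq:cont} is solvable is open. It remains to bound the solutions independently of $\varepsilon$.

We measure sections of $\Sy$ with the Euclidean norm $|s|^2=2\la s,h_0\ra^2-\la s,s\ra$. Put
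\[ a=\la\nabla h,h_0\ra/u,\qquad b=\la h,\nabla h_0\ra/u,\qquad v=\nabla h-a\otimes h .\]
Then $b$ is bounded, $d\log u=a+b$ and $\la v,h_0\ra=0$. The Cauchy--Schwarz inequality in $h^\perp$ gives $|a|^2\leq(1-u^{-2})e$, so $|v|^2=e-|a|^2\geq e/u^2$. From \eqref{eq:cont} we get
\begin{equation}\label{eq:logu}
\Delta\log u=|v|^2+\varepsilon\Big(u-\frac1u\Big)+\frac{2\tr_g\la v,\nabla h_0\ra+\la h,\Delta h_0\ra}{u}-|b|^2\geq\frac12|v|^2-K .
\end{equation}

Suppose that $\sup u\to\infty$ along a sequence of solutions. By \eqref{eq:logu} and the weak Harnack inequality \cite[Theorem 8.18]{GT}, the functions $\sup\log u-\log u$ are bounded in $L^1$. Hence $1/u\to0$ in measure. Integrating \eqref{eq:logu} then shows that $v$ is bounded in $L^2$, so $v/u\to0$ in $L^1$. The bounded sections $\vartheta=h/u$ satisfy
\[ \nabla\vartheta=v/u-\la\vartheta,\nabla h_0\ra\otimes\vartheta,\qquad \la\vartheta,h_0\ra=1,\qquad\la\vartheta,\vartheta\ra=u^{-2}. \]
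They are bounded in $W^{1,2}$, so a subsequence converges in $L^2$. The limit is null, nowhere zero, and a weak solution of $\nabla\vartheta=-\la\vartheta,\nabla h_0\ra\otimes\vartheta$. It is therefore smooth and spans a parallel null line, contrary to the hypothesis.

Thus $u$ is uniformly bounded. The Bochner formula of Eells and Sampson \cite{ES} then gives $\Delta e\geq-K(e+1)$. Indeed, the target has non-positive curvature, and the terms due to $R$, to $\nabla g$ and to the right side of \eqref{eq:cont} are of lower order. By \eqref{eq:logu}, $\Delta(e+A\log u)\geq e-K$ for a large constant $A$, and the maximum principle bounds $e$. Elliptic regularity bounds all derivatives of $h$. Hence \eqref{eq:cont} is solvable for every $\varepsilon\in(0,1]$, and a subsequence of solutions converges as $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SL}]
We may assume that there is a unit section $h$ with $\tau(h)=0$. Write $\Box h=Q\otimes h+P$ with $P\in\Sy\otimes h^\perp$. The form
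\[ Q(Y,Y)=-\sum_{q\in\{1,i,j,k\}}\la\nabla_{qY}h,\nabla_{qY}h\ra \]
is positive semidefinite, so $\la Q,Q\ra\geq0$. The equation $\tau(h)=0$ means that $P\in g^\perp\otimes h^\perp$, and on this bundle the product metric is positive definite. Since $\la\Box h,\Box h\ra=\la Q,Q\ra+\la P,P\ra$, the first identity of Lemma \ref{lem:int} gives $P=0$. The second one then reads $\int_M\la Q,h\ra\,\mu=0$, which forces $Q=0$. So $h$ is parallel, and it is a hyper-K\"ahler metric.
\end{proof}

\section{The structure theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $M$ be a compact hypercomplex 8-manifold which is simply connected or, more generally, whose fundamental group has property (T). Then at least one of the following holds.
\begin{enumerate}
\item[\rm(i)] $M$ is hyper-K\"ahler.
\item[\rm(ii)] There is a Seifert fibration of $M$ over a compact hyper-K\"ahler 4-orbifold, holomorphic for each $J_a$, whose general fibre is a torus or a quaternionic Hopf surface.
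\item[\rm(iii)] $M$ has an Euler field, and an arbitrarily small deformation of $M$ is a twisted Swann bundle over a compact anti-self-dual orbifold.
\end{enumerate}
In cases {\rm(i)} and {\rm(ii)} the fundamental group is finite.
\end{theorem}

In view of Sections \ref{sec:ricci} and \ref{sec:SL}, it remains to study a parallel quaternionic line subbundle $\V\subset TM$. Put $\N=TM/\V$. For $V\in\V$, the Bianchi identity shows that $R(V,Y)Z$ modulo $\V$ is symmetric in $Y,Z$. So $R(V,\cdot)$ acts trivially on $\N$, by Lemma \ref{lem:sym}. Therefore $\nabla$ and the $J_a$ are projectable, and the local leaf spaces are hypercomplex 4-manifolds.

\begin{proposition}\label{prop:thk}
If $b_1(M)=0$, then $\N$ has a parallel metric. That is, the foliation $\V$ is transversely hyper-K\"ahler.
\end{proposition}

\begin{proof}
Let $\sigma$ be the Ricci form of the local leaf spaces, and suppose that $\sigma\not\equiv0$. By analyticity and compactness, there is $l$ such that the transverse derivatives $\nabla^j\sigma$, $0\leq j\leq l$, have no common zero. There is a unique metric $\gamma$ in the conformal class of $\N$ with $\sum_{j\leq l}|\nabla^j\sigma|^2_\gamma=1$. It is smooth and projectable, so the foliation is Riemannian. By \eqref{eq:theta} applied to $\vol_\gamma$, we have $\sigma=d\theta$ with $\theta$ projectable. Then
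\[ d(\theta\wedge\sigma)=\sigma\wedge\sigma=-|\sigma|^2_\gamma\vol_\gamma, \]
which contradicts (F2). Hence $\Lambda^4\N$ is flat. Since $b_1(M)=0$, it has a parallel section, which defines the required metric.
\end{proof}

\begin{proposition}\label{prop:compact}
If $\pi_1(M)$ has property (T), then all leaves of $\V$ are compact.
\end{proposition}

\begin{proof}
Suppose first that the transverse metric is flat. Then there is a developing submersion $D\colon\widetilde M\to\R^4$, equivariant for an isometric action of $\pi_1(M)$. We may assume that the action fixes $0$. Then $|D|^2$ descends to a function on $M$ with no maximum, which is absurd.

By analyticity, the transverse metric is therefore not flat on any open set. Two consequences follow. There is no non-zero local parallel transverse field, since a hyper-K\"ahler 4-manifold with such a field is flat. Also, the sheaf $\fa$ of (F3) has no open orbit, since a locally homogeneous Ricci-flat metric is flat \cite{AK,Spiro}. We must show that $\fa=0$.

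Let $Y\in\fa$ vanish at a point where the orbits have maximal dimension. At that point $\nabla Y$ takes values in the tangent space of the orbit, so it is not invertible. It is also $\H$-linear, so it is zero, and $Y=0$. Hence $\dim\fa\leq3$.

Suppose that $\fa\cong\R^3$, with basis $Y_1,Y_2,Y_3$, and let $\omega_a$ be the transverse K\"ahler forms. The functions $\omega_a(Y_i,Y_j)$ are constant. The restrictions of the $\omega_a$ to a 3-plane are $e^{23},e^{31},e^{12}$ in an orthonormal coframe, so they determine the metric on it. Hence $|Y_i|$ is constant. Bochner's formula for the transverse Laplacian,
\begin{equation}\label{eq:killing}
\Delta|Y|^2=2|\nabla Y|^2\qquad(Y\in\fa),
\end{equation}
makes $Y_i$ parallel, which is impossible.

There remain three cases. Either $\dim\fa\leq2$; or $\fa$ is simple, with automorphism group $\SO(3)$ or $\SO(2,1)$; or $\dim\fa=3$ and $[\fa,\fa]$ has dimension 1 or 2. By the fixed point properties recalled in Subsection \ref{sub:fol}, the group $\pi_1(M)$ has bounded image in $\GL(2,\R)$ and in $\SO(2,1)$, and an extension of two of its orthogonal representations splits. So in each case the monodromy of $\fa$ preserves an inner product. For a local orthonormal basis $Y_i$, the function $\sum|Y_i|^2$ is defined on all of $M$. By \eqref{eq:killing} and the strong maximum principle it is constant, and the $Y_i$ are parallel. Hence $\fa=0$.
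\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $b_1(M)=0$. If $\rho\not\equiv0$, then by Theorems \ref{thm:ricci} and \ref{thm:swann} either (iii) holds, or there is a parallel $\V$ with flat leaves. If $\rho\equiv0$, then by Theorem \ref{thm:SL} either (i) holds, or there is a parallel $\V$. In case (i), $\pi_1(M)$ is virtually abelian by the Cheeger--Gromoll theorem, and hence finite.

Assume that there is a parallel $\V$. By Propositions \ref{prop:thk} and \ref{prop:compact}, its leaves are the fibres of a Seifert fibration over a compact hyper-K\"ahler orbifold $B$. By \cite{Boyer}, the general fibre $F$ is a torus, a quaternionic Hopf surface or a K3 surface. The orbifold fundamental group of a compact Ricci-flat orbifold is an extension of a crystallographic group by a finite group \cite{BZ}, and $\pi_1(F)$ is virtually abelian. So $\pi_1(M)$ is amenable, and hence finite. If $F$ is not a K3 surface, we are in case (ii).

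Suppose that $F$ is a K3 surface. Every fibre is then a hypercomplex 4-manifold covered by $F$, so by \cite{Boyer} there are no exceptional fibres. Thus $B$ is a manifold with finite fundamental group, hence a K3 surface, and $M$ is simply connected. The fibres are not flat, so $\rho\equiv0$. As $TM$ and $\N$ both have parallel volume forms, $\V$ has a parallel metric. Let $\omega_1,\omega_2,\omega_3$ be its K\"ahler forms.

The form $\omega_2+i\omega_3$ is a parallel, hence holomorphic, section of the relative canonical bundle for $J_1$. Its periods are holomorphic functions on $B$, so they are constant. The same holds for $\omega_3+i\omega_1$ and $J_2$. By the local Torelli theorem \cite[Chapter VIII]{BHPV}, the fibration is locally holomorphically trivial for $J_1$ and for $J_2$.

Let $\Psi_a\colon B_0\times F\to M$, $a=1,2$, be such trivializations near a point $b_0$, both equal to the identity on the fibre $F$ over $b_0$. The map $\Psi_a(b,\cdot)$ preserves $J_a$ and the class $[\omega_a]$. It is therefore an isometry, by the uniqueness of Ricci-flat K\"ahler metrics. Since $F$ has no Killing fields, $\Psi_1=\Psi_2$. So $M$ is locally a hypercomplex product of two hyper-K\"ahler manifolds. Being simply connected, it is hyper-K\"ahler.
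\end{proof}

\begin{remark}
The three cases all occur among simply connected manifolds. The Hilbert square of a K3 surface is of type (i). The torus and Hopf bundles over K3 surfaces in \cite{Joyce,Swann} are of type (ii). The group $\SU(3)$ is of type (iii).
\end{remark}

\section{Non-existence of hypercomplex structures}\label{sec:non}

\subsection{Simply connected manifolds}

\begin{corollary}\label{cor:betti}
Let $M$ be a compact simply connected hypercomplex 8-manifold which is not hyper-K\"ahler. Then $\chi(M)=0$, and
\[ (b_3,b_4)=(b_2+1,\,0)\qquad\text{or}\qquad(b_3,b_4)=(4b_2+9,\,6b_2+16). \]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, $M$ is a Seifert fibration over a compact oriented 4-orbifold $B$. Its fibre has the rational cohomology of $S^1\times S^3$ or of $T^4$, so $\chi(M)=0$. The orbifold fundamental group of $B$ is trivial. We may therefore use the rational Leray--Serre spectral sequence with constant coefficients. By Poincar\'e duality, the Betti numbers of $B$ are $1,0,l,0,1$ for some $l$. Since $b_1(M)=0$, the differential $d_2$ embeds the first cohomology of the fibre in $H^2(B)$. In particular, $d_2$ maps onto $H^4(B)$.

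For the fibre $S^1\times S^3$, the class of degree 3 then survives. The Poincar\'e polynomial of $M$ is $(1+(l-1)t^2+(l-1)t^3+t^5)(1+t^3)$, which gives the first alternative.

For the fibre $T^4$, the differential $d_2$ is injective on $H^r(T^4)$ for all $r\geq1$. Hence $b_2=l-4$ and $b_3=4l-1-6$. The value of $b_4$ follows from $\chi(M)=0$.
\end{proof}

\begin{corollary}
Let $k\geq1$ with $k\neq8$. The connected sum of $k+1$ copies of $S^3\times S^5$ and $k$ copies of $S^4\times S^4$ is parallelizable, but it admits no hypercomplex structure.
\end{corollary}

\begin{proof}
This manifold is even-dimensional and stably parallelizable, with $\chi=0$, so it is parallelizable. It is not hyper-K\"ahler because $b_2=0$. The values $(b_3,b_4)=(k+1,2k)$ are excluded by Corollary \ref{cor:betti}.
\end{proof}

\subsection{Compact quotients of $\SL(3,\R)$}

\begin{theorem}\label{thm:SL3}
Let $\Gamma$ be a uniform lattice in $\SL(3,\R)$. Then the manifold $M=\Gamma\backslash\SL(3,\R)$ admits no hypercomplex structure.
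\end{theorem}

\begin{proof}
The group $\pi_1(M)$ is a lattice in the double cover of $\SL(3,\R)$. It is infinite and has property (T), and its centre is finite by the Borel density theorem. If $M$ were hypercomplex, it would be of type (iii) in Theorem \ref{thm:main}. It would then carry a locally free action of $S^1\times\SU(2)$.

The orbits of $S^1$ represent a central element of $\pi_1(M)$, which has finite order. So a finite cover of $S^1\times\SU(2)$ acts locally freely on $\widetilde M$. Let $T$ be its maximal torus, of dimension 2. Then $H^*_T(\widetilde M;\Q)=H^*(\widetilde M/T;\Q)$ vanishes in degrees greater than 6.

On the other hand, $\widetilde M$ is homotopy equivalent to $S^3$. By the Gysin sequence, $H^*_T(\widetilde M;\Q)$ contains $\Q[x,y]/(e)$, where $x,y$ have degree 2 and $e$ has degree 4. This ring is non-zero in every even degree, a contradiction.
\end{proof}

\begin{remark}
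Uniform lattices in $\SL(3,\R)$ exist \cite{Borel}, and a left-invariant structure descends to $\Gamma\backslash\SL(3,\R)$. So Theorem \ref{thm:SL3} implies the non-existence theorem of \cite{AGT}, without using the classification of left-invariant complex structures on $\SL(3,\R)$. It also shows that the non-invariant hypercomplex structure on $\SL(3,\R)$ constructed in \cite{AGT} is not preserved by any uniform lattice.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} D. V. Alekseevskii, B. N. Kimel'fel'd, Structure of homogeneous Riemannian spaces with zero Ricci curvature, \emph{Funct. Anal. Appl.} \textbf{9} (1975), 97--102.

\bibitem{Alv} J. A. \'Alvarez L\'opez, The basic component of the mean curvature of Riemannian foliations, \emph{Ann. Global Anal. Geom.} \textbf{10} (1992), 179--194.

\bibitem{AGT} A. Andrada, A. Garrone, A. Tolcachier, Hypercomplex structures on special linear groups, arXiv preprint (2024).

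\bibitem{AHS} M. F. Atiyah, N. J. Hitchin, I. M. Singer, Self-duality in four-dimensional Riemannian geometry, \emph{Proc. Roy. Soc. London Ser. A} \textbf{362} (1978), 425--461.

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{BK} E. Bedford, M. Kalka, Foliations and complex Monge--Amp\`ere equations, \emph{Comm. Pure Appl. Math.} \textbf{30} (1977), 543--571.

\bibitem{BHV} B. Bekka, P. de la Harpe, A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{Borel} A. Borel, Compact Clifford--Klein forms of symmetric spaces, \emph{Topology} \textbf{2} (1963), 111--122.

\bibitem{BZ} J. Borzellino, S.-H. Zhu, The splitting theorem for orbifolds, \emph{Illinois J. Math.} \textbf{38} (1994), 679--691.

\bibitem{Boyer} C. P. Boyer, A note on hyperhermitian four-manifolds, \emph{Proc. Amer. Math. Soc.} \textbf{102} (1988), 157--164.

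\bibitem{BFGV} B. Brienza, A. Fino, G. Grantcharov, M. Verbitsky, On the structure of compact strong HKT manifolds, \emph{Comm. Math. Phys.} \textbf{407} (2026); arXiv:2505.06058.

\bibitem{BFGVe} B. Brienza, U. Fowdar, G. Gentili, L. Vezzoni, The holonomy of the Obata connection on Joyce hypercomplex manifolds, arXiv:2509.07722.

\bibitem{Cor} K. Corlette, Flat $G$-bundles with canonical metrics, \emph{J. Differential Geom.} \textbf{28} (1988), 361--382.

\bibitem{CH} V. Cort\'es, K. Hasegawa, The quaternionic/hypercomplex-correspondence, \emph{Osaka J. Math.} \textbf{58} (2021), 213--238.

\bibitem{Dom} D. Dom\'inguez, Finiteness and tenseness theorems for Riemannian foliations, \emph{Amer. J. Math.} \textbf{120} (1998), 1237--1276.

\bibitem{ES} J. Eells, J. H. Sampson, Harmonic mappings of Riemannian manifolds, \emph{Amer. J. Math.} \textbf{86} (1964), 109--160.

\bibitem{Ferus} D. Ferus, Totally geodesic foliations, \emph{Math. Ann.} \textbf{188} (1970), 313--316.

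\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GLV} G. Grantcharov, M. Lejmi, M. Verbitsky, Existence of HKT metrics on hypercomplex manifolds of real dimension 8, \emph{Adv. Math.} \textbf{320} (2017), 1135--1157.

\bibitem{Joyce} D. Joyce, Compact hypercomplex and quaternionic manifolds, \emph{J. Differential Geom.} \textbf{35} (1992), 743--761.

\bibitem{KN} S. Kobayashi, K. Nomizu, \emph{Foundations of differential geometry}, Vol. I, Interscience, 1963.

\bibitem{Mol} P. Molino, \emph{Riemannian foliations}, Progr. Math. 73, Birkh\"auser, 1988.

\bibitem{Ob} M. Obata, Affine connections on manifolds with almost complex, quaternion or Hermitian structure, \emph{Japan. J. Math.} \textbf{26} (1956), 43--77.

\bibitem{PPS} H. Pedersen, Y. S. Poon, A. Swann, Hypercomplex structures associated to quaternionic manifolds, \emph{Differential Geom. Appl.} \textbf{9} (1998), 273--292.

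\bibitem{Sam} J. H. Sampson, Applications of harmonic maps to K\"ahler geometry, \emph{Contemp. Math.} \textbf{49} (1986), 125--134.

\bibitem{Sol} A. Soldatenkov, Holonomy of the Obata connection on $\SU(3)$, \emph{Int. Math. Res. Not.} (2012), 3483--3497.

\bibitem{Spiro} A. Spiro, A remark on locally homogeneous Riemannian spaces, \emph{Results Math.} \textbf{24} (1993), 318--325.

\bibitem{Swann} A. Swann, Twisting Hermitian and hypercomplex geometries, \emph{Duke Math. J.} \textbf{155} (2010), 403--431.

\bibitem{Tar} C. Tarquini, Feuilletages conformes, \emph{Ann. Inst. Fourier} \textbf{54} (2004), 453--480.

\bibitem{UY} K. Uhlenbeck, S.-T. Yau, On the existence of Hermitian-Yang-Mills connections in stable vector bundles, \emph{Comm. Pure Appl. Math.} \textbf{39} (1986), S257--S293.

\bibitem{Ver} M. Verbitsky, Hypercomplex varieties, \emph{Comm. Anal. Geom.} \textbf{7} (1999), 355--396.

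\end{thebibliography}

\end{document}
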